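\documentclass{amsart}

\usepackage{amsmath,amssymb,yhmath}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{introthm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Dcap}{\wideparen{\mathcal D}}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\renewcommand{\O}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\bC}{\mathbf C}
\newcommand{\bL}{\mathbb L}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
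\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title[Gauss--Manin connections converge uniformly]{Gauss--Manin connections converge uniformly and extend to coadmissible equivariant $\D$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gauss--Manin connection of a smooth proper family over the $p$-adic open unit polydisc is trivial on a polydisc whose radius depends only on $p$ and the rank $b$, and on the whole polydisc if $p>b+1$. No assumption is made on the reduction of the family. The bound holds for all de Rham local systems, for which it is optimal, and extends a theorem of Dwork and Robba on algebraic functions. We then prove the conjecture of Ardakov and Wadsley that equivariant Gauss--Manin connections on the $p$-adic upper half-plane have coadmissible pushforwards to the projective line. Equivariance under an arbitrarily small open subgroup of $\GL_2(F)$ is enough.
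\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The solutions of a complex linear differential equation converge up to the nearest singularity. Over a $p$-adic field this fails badly: the equation $y'=cy$ has no finite singularity, and the radius of convergence of its solution can be arbitrarily small.

Equations of geometric origin are expected to do better. If a family over a disc has a smooth proper formal model, then its Gauss--Manin connection comes from an $F$-crystal, and its solutions converge on whole residue discs \cite{Katz,BO}. For a family over a number field this applies at almost all primes, and it underlies the link between periods and $G$-functions \cite{Andre}. However, the excluded primes depend on the family, and the argument says nothing about them.

In relative dimension zero no model is needed. Dwork and Robba \cite{DR} proved that an algebraic function of degree less than $p$ has the natural radius of convergence, and raised the same question for solutions of linear differential equations; see also \cite{BS}. A bound in terms of the degree alone is a key ingredient in L\"utkebohmert's $p$-adic Riemann existence theorem \cite{Lut}. Our first purpose is to prove such a bound in every relative dimension, with the best constant.

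Throughout, $K$ is a complete discretely valued field of characteristic $0$ whose residue field is perfect of characteristic $p$. Put $\omega=|p|^{1/(p-1)}$ and, for $b\geq1$,
\[
\rho(b)=\begin{cases}
1&\text{if } b<p-1,\\
\omega|p|^n&\text{if } p^{n-1}(p-1)\leq b<p^n(p-1),\quad n\geq1.
\end{cases}
\]
A de Rham $\ZZ_p$-local system $\bL$ on a smooth rigid analytic $K$-variety $U$ has an associated vector bundle with integrable connection $D_\dR(\bL)$ \cite{Scholze}. If $f\colon Y\to U$ is proper and smooth, then the Gauss--Manin connection $\E^q=R^qf_*\Omega^\bullet_{Y/U}$ is of this form, with $\bL=R^qf_*\ZZ_p$; see \cite[Theorem 8.8]{Scholze} and \cite[Lemma 5.1]{BW}.

\begin{introthm}\label{thm:radius}
Let $\bL$ be a de Rham $\ZZ_p$-local system of rank $b$ on an open unit polydisc over $K$. Then $D_\dR(\bL)$ has a basis of horizontal sections on the open polydisc of radius $\rho(b)$. In particular, this holds for every Gauss--Manin connection of rank $b$.

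For each $p$ and $b$ there is an $\bL$ for which no larger radius works.
\end{introthm}

For example, take a smooth proper family over $\mathbb A^1\setminus S$, defined over a number field, with $0\notin S$ and with $q$-th Betti number $b$. At \emph{every} place $v$ above $p$, the solutions at $0$ of its Picard--Fuchs system $\E^q$ converge for
\[
|z|_v<\rho(b)\min_{s\in S}|s|_v .
\]
When $p>b+1$ they converge up to the nearest point of $S$, however bad the reduction of the family is at $v$.

Shimizu \cite{Shimizu} proved that a de Rham local system becomes semistable on some neighbourhood of a given point after a finite extension of constants. Theorem~\ref{thm:radius} makes this neighbourhood independent of the local system. (For recent work on relative $p$-adic monodromy theorems, which we do not use, see \cite{DMY,Du}.)

\begin{introthm}\label{thm:monodromy}
Let $\bL$ be as in Theorem~\ref{thm:radius} and let $r<\rho(b)$. After a finite extension of $K$, the local system $\bL$ is semistable at every classical point $x$ with $|x|\leq r$.
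\end{introthm}

Our second purpose concerns behaviour at a boundary. Bode and Wiersig \cite{BW} proved that pushforwards of Gauss--Manin connections along Zariski-open immersions are coadmissible $\Dcap$-modules. Their method rests on logarithmic extensions, which do not exist when the boundary is a profinite set. Theorem~\ref{thm:radius} gives a substitute that makes sense for any boundary: solutions converge over a fixed proportion of the distance to it.

Let $F\subseteq K$ be a finite extension of $\bQ_p$, let $\bP$ be the rigid analytic projective line over $K$, and let $j\colon\Omega=\bP\setminus\bP^1(F)\hookrightarrow\bP$ be the $p$-adic upper half-plane. We use Ardakov's theory of equivariant $\D$-modules \cite{Ardakov}. As in that work, group actions on rigid spaces are assumed continuous.

\begin{introthm}\label{thm:AW}
Let $G$ be any open subgroup of $\GL_2(F)$ or of $\SL_2(F)$, and let $f\colon\Sigma\to\Omega$ be proper, smooth and $G$-equivariant. Then, for every $q\geq0$, the direct image
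\[
j_*\E^q
\]
is a coadmissible $G$-equivariant $\D$-module on $\bP$.
\end{introthm}

For $G=G^0=\{g:|\det g|=1\}$ this is the conjecture of Ardakov and Wadsley recorded in \cite[\S1.2]{BW}. Theorem~\ref{thm:AW} is stronger, since $G$ may be compact, and compact groups have many more equivariant families (Remark~\ref{rem:examples}). By Ardakov's localisation theorem \cite[Theorem C]{Ardakov}, the strong dual of $\E^q(\Omega)$ is an admissible locally analytic representation of $G\cap\SL_2(F)$.

Ardakov and Wadsley \cite{AW} treated torsion $G^0$-equivariant line bundles with connection. Admissibility results for the Drinfeld tower were obtained through the $p$-adic Langlands correspondence or completed cohomology in \cite{DLB,Pan,QS}. A different finiteness property, compact presentation, was established for equivariant bundles by Li, Su and Wu \cite{LSW}, who note that admissibility is not known in general. Our proof is local, and near a point of $\bP^1(F)$ it uses only the translations in $G$.

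\subsection{Proofs of the main theorems}

By Dwork's transfer principle, Theorem~\ref{thm:radius} is a statement about the Gauss point of a disc. There we apply the $p$-adic monodromy theorem for imperfect residue fields, due to Morita \cite{Morita} and Ohkubo \cite{Ohkubo}. It shows that the connection becomes trivial on a Galois covering of the generic disc whose group $P$ is a $p$-group. We have no control over $P$, but we prove that its character on the space of solutions takes \emph{rational} values. Roquette's theorem on representations of $p$-groups then reduces the problem to coverings of small degree. Rational characters play a similar role in the bound of Brumer and Kramer \cite{BK} for conductors of abelian varieties. This occupies Section~\ref{sec:inertia}.

For Theorem~\ref{thm:AW} we follow a ray in the Bruhat--Tits tree and let $h_m$ be the dimension of the translation-invariant de Rham cohomology contributed by its $m$-th vertex. Coadmissibility follows once $h_m=0$ for large $m$. Theorem~\ref{thm:radius} and a determinant estimate bound the total cohomology contributed by any one vertex. On the other hand, semicontinuity on Schneider--Teitelbaum's character variety shows that each invariant class forces classes for a positive proportion of all characters of the translation group up to a given conductor. Comparing the two counts gives $\sum h_m<\infty$. This is carried out in Section~\ref{sec:equivariant}. When $G=G^0$ there are only two orbits of vertices and the uniform bound is automatic; Theorem~\ref{thm:radius} is what allows us to take $G$ small.

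\subsection{Outlook: Drinfeld spaces of higher dimension}

Theorem~\ref{thm:radius} holds in all dimensions, so it also controls Gauss--Manin connections near the boundary of the Drinfeld space for $\GL_d(F)$. It is natural to ask whether Theorem~\ref{thm:AW} holds there for compact open subgroups. Our counting argument uses that each vertex contributes in a single cohomological degree, and we do not address this question.

\section{Finiteness preliminaries and radii}\label{sec:prelim}

\subsection{Coadmissible modules}

Banach and Fr\'echet spaces are over $K$, and module structures on them are jointly continuous. Every Banach space is isomorphic to some $c_0(I)$, so completed tensor product with it preserves short exact sequences of Fr\'echet spaces. A continuous map of Fr\'echet spaces with finite-dimensional cokernel has closed image.

Let $B$ be a Banach algebra. We call a map $u\colon M'\to M$ of Fr\'echet $B$-modules \emph{nuclear} if $u(x)=\sum_i\lambda_i(x)y_i$, where the $\lambda_i\colon M'\to B$ are equicontinuous and $B$-linear and $y_i\to0$ in $M$. We need the following form of Schwartz's lemma; compare \cite{KiehlFin}.

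\begin{lem}\label{lem:schwartz}
If $s\colon M'\to M$ is a continuous $B$-linear surjection and $u$ is nuclear, then the cokernel of $s-u$ is finitely generated over $B$.
\end{lem}

\begin{proof}
Lift $(y_i)$ to a null sequence $(x_i)$ in $M'$. Choose $i_0$ with $\|\lambda_i(x_k)\|\leq 1/2$ for all $i$ and all $k\geq i_0$, and put $v(x)=\sum_{k\geq i_0}\lambda_k(x)x_k$. Then $\sup_i\|\lambda_i(vx)\|\leq\frac12\sup_i\|\lambda_i(x)\|$. Hence $\sum_nv^nx$ converges and $1-v$ is surjective. It follows that $M=s(1-v)M'\subseteq(s-u)M'+\sum_{i<i_0}By_i$.
\end{proof}

\begin{lem}\label{lem:criterion}
Let $B=\varprojlim B_n$ be a Fr\'echet--Stein algebra \cite{ST03} and $A\to B$ a continuous map from a Banach algebra. Let $M=\varprojlim M^m$ be an inverse limit of Banach $B$-modules, such that $M$ is dense in each $M^m$ and the action on each $M^m$ extends to some $B_n$. Assume that:
\begin{itemize}
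\item[(a)] for each $m$ there is a bounded sequence $(y_i)$ in $M^{m+1}$ which defines a surjection $c_0(A)\to M^{m+1}$ and tends to zero in $M^m$;
\item[(b)] for each $n$ there is an $m$ such that every continuous $B$-linear map from $M$ to a Banach $B_n$-module extends continuously to $M^m$.
\end{itemize}
Then $M$ is coadmissible, and its topology is the canonical one.
\end{lem}

\begin{proof}
The Hausdorff completed tensor product $B_n\hot_BM^m$ is universal for continuous $B$-linear maps from $M^m$ to Banach $B_n$-modules. By (b) and density, it is independent of $m$ for large $m$. Call it $M_n$; it has the same universal property for maps from $M$. By (a), $M_n$ is a quotient of $c_0(B_n)$ in which the standard basis tends to zero. Lemma~\ref{lem:schwartz} with $u=s$ shows that $M_n$ is finitely generated. Therefore $B_n\otimes_{B_{n+1}}M_{n+1}$ is a Banach module, and it equals $M_n$ by the universal property. Finally, each $M_n$ receives a map from some $M^m$, and each $M^m$ receives a map from some $M_n$. These maps are compatible by density, so $M\cong\varprojlim M_n$ topologically.
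\end{proof}

Let $G$ be as in Theorem~\ref{thm:AW} and let $\pi$ be a uniformiser of $F$. For $g\in G$ near $1$, let $u_g$ be the vector field on $\bP$ determined by $\log g$. Let $X\subsetneq\bP$ be affinoid, and let $H\leq G$ be a compact open subgroup which is \emph{$X$-small}: it stabilises $X$, an affine formal model, and a free Lie lattice $\mathfrak L$. Ardakov \cite[\S3]{Ardakov} constructs a Fr\'echet--Stein algebra
\[
\Dcap(X,H)=\varprojlim_n\ \widehat{U(\pi^n\mathfrak L)}_K\rtimes_{H_n}H,
\]
in which $\D(X)\rtimes H$ is dense. Here the $H_n$ are open normal subgroups shrinking to $1$, and the $n$-th crossed product identifies $g\in H_n$ with $\exp(u_g)$. A coadmissible module $M$ over this algebra defines a sheaf on $X$, with
\[
\Loc(M)(V)=\Dcap(V,H')\,\wideparen\otimes_{\Dcap(X,H')}\,M
\]
for affinoid $V\subseteq X$ and $V$-small $H'\leq H$. An equivariant locally Fr\'echet $\D$-module is \emph{coadmissible} if it has this form on the members of an admissible covering.

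We call a $G$-equivariant vector bundle with connection $\E$ on $\Omega$ \emph{strongly equivariant} if, for each affinoid $V\subset\Omega$, all $g$ sufficiently near $1$ act on $\E(V)$ as $\exp(\nabla_{u_g})$. Write $X\cap\Omega=\bigcup U_m$ as a quasi-Stein union of $H$-stable affinoids. For such $\E$, the $n$-th crossed product acts on $\E(U_m)$ once $n$ is large. Thus $\E(X\cap\Omega)=\varprojlim\E(U_m)$ is a Fr\'echet $\Dcap(X,H)$-module.

\begin{lem}\label{lem:sheaf}
If $M=\E(X\cap\Omega)$ is coadmissible with its given topology, then $\Loc(M)\cong(j_*\E)|_X$.
\end{lem}

\begin{proof}
For affinoid $V\subseteq X$, the action of $\Dcap(V,H')$ on the spaces $\E(V\cap U_m)$ gives continuous maps
\[
\O(V)\hot_{\O(X)}M\xrightarrow{\ \beta\ }\Loc(M)(V)\xrightarrow{\ \alpha\ }\E(V\cap\Omega).
\]
The maps $\alpha$ are $\D$-linear, $H$-equivariant and compatible with restriction. The composite $\alpha\beta$ is a topological isomorphism, being the inverse limit of the isomorphisms $\O(V)\hot_{\O(X)}\E(U_m)\cong\E(V\cap U_m)$. The image of $\beta$ is dense, because $\D(V)\rtimes H'=\O(V)\cdot(\D(X)\rtimes H')$. So $\beta(\alpha\beta)^{-1}\alpha$ is the identity on a dense subspace, and $\alpha$ is an isomorphism.
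\end{proof}

\subsection{Generic radii}\label{sec:radii}

We recall some standard notions from \cite[Chapter 9]{Kedlaya}. Let $\cK$ be the completion of $K(z)$ for the Gauss norm, and $D$ a finite-dimensional $\cK$-vector space with a connection $\partial=\nabla_{d/dz}$. Let $G_k$ be the matrix of $\partial^k/k!$ on a basis. The \emph{generic radius} is
\[
R(D)=\min\bigl(1,\liminf_k|G_k|^{-1/k}\bigr).
\]
The Taylor map $f\mapsto f(z+x)$ pulls $D$ back to a connection $D_\Delta$ on the \emph{generic disc} $\Delta=\{|x|<1\}$, taken over any complete extension of $\cK$. The number $R(D)$ is the largest $r\leq1$ such that $D_\Delta$ is trivial on $|x|<r$. At the Gauss point of a disc $|z-a|\leq|c|$ we define the generic radius using the coordinate $(z-a)/c$.

If $D$ comes from a connection on the closed unit disc, then $|G_k(0)|\leq|G_k|$. So the formal solutions at $0$ converge for $|z|<R(D)$. This is Dwork's transfer principle. These solutions form a basis there, since a nonzero horizontal section on a disc has no zero.

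\section{Inertia and radii of convergence}\label{sec:inertia}

In this section we prove the local form of Theorem~\ref{thm:radius}.

\begin{thm}\label{thm:generic}
Let $S$ be the closed unit disc with finitely many residue discs removed, and $\bL$ a de Rham $\ZZ_p$-local system of rank $b$ on $S$. Then $D=D_\dR(\bL)(S)\otimes_{\O(S)}\cK$ satisfies $R(D)\geq\rho(b)$.
\end{thm}

We first recall the period rings involved, from \cite{Brinon} and \cite[\S\S3--4]{Ohkubo}. Let $C$ be the completion of $\overline\cK$. Let $A_\cris\subset B_\st\subset B_\dR$ be Fontaine's rings for $C$, with the convention $\log p=0$; they are stable under $\Gal(\overline\cK/\cK)$. For a finite extension $\cL/\cK$, choose a lift $t\in\O_\cL$ of a $p$-basis of the residue field, a Cohen subfield $\cL_0\subseteq\cL$ containing $t$, and a system $t^\flat$ of $p$-power roots of $t$. With $u=t-[t^\flat]$, Brinon's rings are
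\[
\O B_\dR^+=B_\dR^+[[u]],\qquad
\O A_\cris=\Bigl\{\sum_kc_k\frac{u^k}{k!}:c_k\in A_\cris,\ c_k\to0\Bigr\},
\]
together with $\O B_\dR=B_\dR\cdot\O B_\dR^+$ and $\O B_\st=B_\st\cdot\O A_\cris$.

The ring $\O B_\dR^+$ is a $\overline\cK$-algebra, independent of these choices, on which $\Gal(\overline\cK/\cK)$ acts. It is the inverse limit of the Banach algebras $\O B_\dR^+/\mathrm{Fil}^r$, in which $\O A_\cris$ has bounded image. The derivation $\partial_t=d/du$ extends $d/dt$ on $\overline\cK$. The ring $\O A_\cris$ contains $\O_{\cL_0}$ and has a Frobenius $\varphi$ with $\varphi(t)=t^p$. In general it is stable only under $\Gal(\overline\cK/\cL)$.

Let $V$ be the stalk of $\bL[1/p]$ at the Gauss point. The comparison isomorphism for $\bL$ specialises to a horizontal, Galois-equivariant isomorphism
\[
V\otimes_{\bQ_p}\O B_\dR\cong D\otimes_\cK\O B_\dR;
\]
compare \cite[\S8]{Shimizu}. So $V$ is a de Rham representation of $\Gal(\overline\cK/\cK)$. The theorem of Morita \cite{Morita} and Ohkubo \cite[Main Theorem]{Ohkubo} states that it is potentially semistable. That is, we can choose $\cL$ so that
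\[
D_\st=(V\otimes\O B_\st)^{\Gal(\overline\cK/\cL)}
\]
has dimension $b$ over $\cL_0$. A basis of $D_\st$ is then a basis of $V\otimes\O B_\st$ over $\O B_\st$, and of $D\otimes_\cK\cL$ over $\cL$. The space $D_\st$ is stable under $\partial_t$ and is spanned by $\varphi(D_\st)$. Consequently
\begin{equation}\label{eq:solvable}
|\partial_t^kd/k!|\,r^k\longrightarrow0\qquad(d\in D_\st,\ r<1).
\end{equation}
This is Dwork's trick: the Taylor series of $\varphi(d)$ is obtained from that of $d$ by applying $\varphi$ to the coefficients and substituting $(t+x)^p-t^p$ for $x$. Convergence on radius $r<1$ therefore implies convergence on radius $\min(r^{1/p},r/|p|)$.

\subsection{A covering of the generic disc}

Let $\cL'$ be the Galois closure of $\cL/\cK$. Choose a finite Galois extension $\cM/\cK$ which contains $\cL'$ and has the following property. Every quadratic extension of intermediate fields of $\cL'/\cK$ is generated by some $\sqrt a$ with $\sqrt[4]a\in\cM$. (This is needed only for $p=2$.) By Epp's theorem \cite{Epp}, after enlarging $\cM$ we may assume that it has ramification index one over a finite extension $K'\subset\cM$ of $K$ with $\mu_4\subset K'$.

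Let $P$ be the inertia group of $\cM/\cK K'$. Its order is the inseparable degree of the residue extension, so it is a $p$-group. Choose $y\in\O_\cM$ whose residue is a separating transcendental element. Then $\cM$ is unramified over the completion of $K'(y)$. Hence $y\mapsto y+s$ extends uniquely to a continuous $\O_{K'}$-algebra map
\[
\tau\colon\O_\cM\to\O_\cM[[s]],\qquad\tau(f)(0)=f.
\]
Let $\Delta'$ be the disc $|s|<1$ over $\cM$, and define $g\colon\Delta'\to\Delta$ by $x=\tau(z)-z$.

The residue of $z$ is the $|P|$-th power of a separating element, so $g$ has Weierstrass degree $|P|$. Its derivative $\tau(dz/dy)$ is invertible on $\Delta'$, so $g$ is finite \'etale. For $\sigma\in P$, the series $\tau(\sigma y)-y$ is congruent to $s$ modulo $\mathfrak m_\cM$. Substituting it for $s$ defines an $\O_\cM$-linear automorphism $\sigma^*$ of $\O_\cM[[s]]$. We have $\sigma^*\tau=\tau\sigma$ by Hensel's lemma, since both sides agree on $y$ and modulo the maximal ideal. Thus $g$ is a Galois covering with group $P$.

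The pullback $g^*D_\Delta$ has sections $(D\otimes_\cK\cM)\otimes_{\cM,\tau}\O(\Delta')$, on which $\sigma\in P$ acts as $\sigma\otimes\sigma^*$. For $d\in D_\st$, the series
\[
h(d)=\sum_{k\geq0}\frac{\partial_t^kd}{k!}\otimes(t-\tau(t))^k
\]
converges by \eqref{eq:solvable}. It is a horizontal section with value $d$ at $s=0$. So $g^*D_\Delta$ is trivial, and its horizontal sections form a representation $W$ of $P$ of dimension $b$ over $\cM$. The value of $\sigma h(d)$ at $s=0$ is
\begin{equation}\label{eq:theta}
\Theta_\sigma(d)=\sum_{k\geq0}\frac{(t-\sigma t)^k}{k!}\,\sigma(\partial_t^kd)\ \in D\otimes_\cK\cM.
\end{equation}

\begin{prop}\label{prop:rational}
\leavevmode
\begin{itemize}
\item[(i)] The character of $W$ takes values in $\bQ$.
\item[(ii)] Let $H\leq P$, and let $\epsilon\colon H\to\{\pm1\}$ be a character which factors through the image of $H$ in $\GL(W)$. Then $\epsilon=\eta^2$ for a character $\eta\colon H\to\mu_4$.
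\end{itemize}
\end{prop}

\begin{proof}
(ii) By \eqref{eq:theta}, elements fixing $\cL'$ act trivially on $W$. So $\epsilon$ factors through the image of $H$ in $\Gal(\cL'/\cK)$. Hence $\epsilon(\sigma)=\sigma(\sqrt a)/\sqrt a$ for some $a$ fixed by $H$ with $\sqrt[4]a\in\cM$. Take $\eta(\sigma)=\sigma(\sqrt[4]a)/\sqrt[4]a$.

(i) Fix $\sigma\in P$ and lift it to $\Gal(\overline\cK/\cK)$. We use Frobenius to bring $t$ and $\sigma t$ close together, as one does to compare crystalline structures for different Cohen rings. Since $\sigma t\equiv t$ modulo $\mathfrak m_\cM$, the element $t^\flat-\sigma t^\flat$ of $\O_{C^\flat}$ is topologically nilpotent. So $t-[\sigma t^\flat]=u+([t^\flat]-[\sigma t^\flat])$ is nilpotent in $\O A_\cris/p$. Put $\cA=\O_\cM\otimes_{\O_{\cL_0}}\O A_\cris$ and
\[
w(\lambda)=\bigl(\sigma t+\lambda(t-\sigma t)\bigr)^{p^n}-[\sigma t^\flat]^{p^n}.
\]
For $n$ large we have $w(1)\in p\,\O A_\cris$ and $w(\lambda)\in p\cA[\lambda]$. Fix such an $n$.

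We claim that for $f\in\varphi^n(\O A_\cris)$ the series
\begin{equation}\label{eq:transport}
\sum_{k\geq0}\frac{(t-\sigma t)^k}{k!}\,\sigma(\partial_t^kf)
\end{equation}
converges in $\O B_\dR^+$ to an element of $\O A_\cris$. Write $f=\sum_ic_i(t^{p^n}-[t^\flat]^{p^n})^i/i!$ with $c_i\to0$ in $A_\cris$. Since $p^i/i!\in\ZZ_p$, the series
\[
\Phi(\lambda)=\sum_i\sigma(c_i)\,w(\lambda)^i/i!
\]
converges in the $p$-adic completion of $\cA[\lambda]$, and $\Phi(1)\in\O A_\cris$. The coefficient of $\lambda^k$ in $\Phi$ maps to the $k$-th term of \eqref{eq:transport}. Indeed, $w(0)\in\mathrm{Fil}^1$, so modulo $\mathrm{Fil}^r$ only the terms with $i<k+r$ contribute to either side, and for these the identity is Taylor's formula for polynomials. So \eqref{eq:transport} converges to $\Phi(1)$, proving the claim.

Choose a basis $d_1,\dots,d_b$ of $D_\st$ inside $\varphi^n(D_\st)$. Each $d_i$ is a finite sum of products $vf$ with $v\in V\otimes B_\st$ and $f\in\varphi^n(\O A_\cris)$. The space $V\otimes B_\st$ is killed by $\partial_t$ and stable under $\sigma$. So the claim gives $\Theta_\sigma(d_i)\in V\otimes\O B_\st$. The matrix of $\sigma$ in the basis $h(d_i)$ of $W$ therefore has entries in $\O B_\st$.

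Its trace $\alpha$ lies in $\bQ(\mu_{|P|})$, because $P$ is a finite $p$-group. Setting $u=0$ shows that $\alpha\in B_\st$. Let $L\subset C$ be the completion of $\cK(\mu_{|P|},z^{1/p^\infty})$. It is discretely valued with perfect residue field, so $L\cap B_\st$ is absolutely unramified by \cite[Th\'eor\`eme 4.2.4]{Fontaine}. As $p$ is totally ramified in $\bQ(\mu_{|P|})$, we get $\alpha\in\bQ$.
\end{proof}

\subsection{Reduction to coverings of small degree}

Let $n\geq0$ be the least integer with $b<p^n(p-1)$. Let $P^{(n)}$ be the intersection of the subgroups of $P$ of index at most $p^n$. It is a normal subgroup.

\begin{lem}\label{lem:group}
The group $P^{(n)}$ acts trivially on $W$.
\end{lem}

\begin{proof}
Let $\chi$ be a nontrivial absolutely irreducible character occurring in $W$. By Proposition~\ref{prop:rational}(i) all its Galois conjugates occur, so $b\geq\chi(1)[\bQ(\chi):\bQ]$. Roquette's theorem \cite{Roquette} gives a subgroup $H\leq P$, say of index $p^c$, and an irreducible character $\psi$ of $H$, such that $\chi=\Ind_H^P\psi$, $\bQ(\psi)=\bQ(\chi)$, and $H/\ker\psi$ is
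\begin{itemize}
\item cyclic, of order $p^a$ say, or
\item (for $p=2$) dihedral, semidihedral or generalised quaternion, of order $2^{a+1}$ say.
\end{itemize}
Here $a\geq1$, and in each case $\psi(1)[\bQ(\psi):\bQ]=p^{a-1}(p-1)$. Hence $p^{a+c-1}(p-1)\leq b$, that is, $a+c\leq n$. So $P^{(n)}$ lies in every subgroup of $H$ of index at most $p^a$.

We deduce that $P^{(n)}\subseteq\ker\psi$. In the cyclic, dihedral and semidihedral cases this holds because $H/\ker\psi$ acts faithfully on a set with $p^a$ elements. In the quaternion case, let $Z$ be a cyclic subgroup of index two in $H/\ker\psi\subset\GL_2$. Let $\epsilon$ be the corresponding quadratic character, and write $\epsilon=\eta^2$ by Proposition~\ref{prop:rational}(ii). We have $-1\in Z$, and every element $\gamma$ outside $Z$ satisfies $\gamma^2=-1$. Thus $\psi\otimes\eta$ has image in the dihedral group $Z\cup\sqrt{-1}\,\gamma Z$ of order $2^{a+1}$, and so it is trivial on $P^{(n)}$. So is $\eta$, since $4\leq2^a$. Hence so is $\psi$.

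As $P^{(n)}$ is normal in $P$, it lies in $\ker\chi$.
\end{proof}

The next estimate is a version of the $p$-adic Rolle theorem; compare \cite{DR,Robert}.

\begin{lem}\label{lem:split}
If $H\leq P$ has index $p^c$, then after a finite extension of $\cM$ the covering $\Delta'/H\to\Delta$ splits completely over $|x|<\omega|p|^c$.
\end{lem}

\begin{proof}
The series $w=\prod_{\sigma\in H}\sigma^*s$ has Weierstrass degree $|H|$, so $\O_\cM[[s]]^H=\O_\cM[[w]]$. Thus $\Delta'/H$ is an open unit disc, and $x$ is an integral power series in $w$ of Weierstrass degree $p^c$. Recentre at any one of its $p^c$ zeros and write $x=\sum_{k\geq1}a_kw^k$, where $|a_{p^c}|=1$. The derivative has no zero on the disc, so $|ka_k|\leq|a_1|$ for all $k$. Hence $|a_1|\geq|p|^c$. Moreover $|a_k|\omega^{k-1}\leq|a_1|$, because $\omega^{k-1}\leq|k|$. So $|w|<\omega$ maps isomorphically onto $|x|<\omega|a_1|$. This gives $p^c$ distinct sections over $|x|<\omega|p|^c$.
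\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
If $n=0$, then $P$ acts trivially on $W$ by Lemma~\ref{lem:group}, and $D_\Delta$ is trivial. Otherwise, extend $\cM$ as in Lemma~\ref{lem:split} and consider a connected component of the preimage in $\Delta'$ of the disc $|x|<\omega|p|^n$. Its stabiliser acts trivially on $P/H$ whenever $[P:H]\leq p^n$, so it lies in $P^{(n)}$. By Lemma~\ref{lem:group}, the sections in $W$ descend from this component to the disc. Hence $R(D)\geq\omega|p|^n=\rho(b)$.
\end{proof}

\section{Equivariant connections of moderate growth}\label{sec:equivariant}

Let $q_F$ be the cardinality of the residue field of $F$, and let $\delta(z)$ be the distance from $z$ to $F$. In this section $X$ is the closed unit disc, $U=X\cap\Omega$, and
\[
U_m=\{z\in X:\delta(z)\geq|\pi|^m\},\qquad
T_{l,m}=\{z\in X:|\pi|^m<\delta(z)<|\pi|^l\},
\]
where $-1\leq l<m$. For $m\geq1$ put
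\[
A_m=\{|\pi|^m<|z|<|\pi|^{m-1}\}\ \subset\ V_m=\{|z|<|\pi|^{m-1},\ \delta(z)>|\pi|^{m+1}\}.
\]
The group $N=\O_F$ acts on functions by $(af)(z)=f(z+a)$. The spaces $T_{m-1,m}$ and $T_{m-1,m+1}$ are the disjoint unions of the translates of $A_m$ and of $V_m$, indexed by $N/\pi^mN$.

Let $\E$ be a connection of rank $b$ on $U$ which is strongly $N$-equivariant: on each affinoid, all small $a\in N$ act as $\exp(a\partial)$. We make two assumptions.
\begin{itemize}
\item[(M)] There is a $\rho>0$ such that $\E$ has generic radius at least $\rho$ at the Gauss point of every disc $|z-a|\leq|\pi|^m$, for $a\in\O_F$ and $m\geq0$.
\item[(F)] The spaces $H^1_\dR(V_m,\E)$ and $H^1_\dR(A_m,\E)$ are finite-dimensional for all $m$.
\end{itemize}
Consider the affinoid algebras
\[
\cA_n=K\langle\pi^n\xi\rangle\otimes_{K[p^2\pi^nN]}K[N],
\]
where $a\in p^2\pi^nN$ maps to $\exp(a\xi)$. We let $\partial$ act on an $\cA_n$-module as $\xi$.

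\begin{thm}\label{thm:extension}
For every $n$ there is an $m$ with the following property. Every continuous linear map from $\E(U)$ to a Banach $\cA_n$-module which commutes with $N$ and $\partial$ extends continuously to $\E(U_m)$.
\end{thm}

\subsection{A uniform bound for de Rham cohomology}

\begin{lem}\label{lem:bound}
The dimension of $H^1_\dR(V_m,\E)$ is bounded independently of $m$.
\end{lem}

\begin{proof}
Let $m\geq2$ and rescale the coordinate by $\pi^m$. Then $V_m$ becomes a fixed space $V$, and
\[
V\subset S_1\subset S_2,\qquad S_i=\{|z|\leq|\pi|^{-i},\ \delta(z)\geq|\pi|^i\},
\]
with $\E$ defined on $S_2$. Put
\[
h=c_0+\pi^2z+\sum_a\frac{\pi^2}{z-a},
\]
where $a$ runs through representatives of $\pi^{-2}\O_F/\pi^3\O_F$, and $c_0\in\pi\O_K$ is chosen so that $h$ has simple zeros. Then $|h|\leq|\pi|$ on $S_1$, while $|h|=1$ at every Shilov point of $S_2$. In particular, multiplication by $h$ is an isometry of $\O(S_2)$.

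Give the free $\O(S_2)$-module $M=\E(S_2)$ the supremum norm for some basis. Fix $\gamma\in K^\times$ with $|\gamma|<\rho|\pi|^2$. By (M) at the Shilov points and the Leibniz rule, $\gamma\partial$ is power-bounded on $M$. So it preserves a bounded open $\O_K$-lattice $\Lambda$. Let $\Lambda_k$ be the image of $\{x\in M:h^kx\in\Lambda\}$ in the finite-dimensional space $M/hM$. Since $h$ is an isometry, all the $\Lambda_k$ lie between two fixed lattices.

The operator $\gamma\partial$ maps $\Lambda\cap h^kM$ to $\Lambda\cap h^{k-1}M$, and on graded pieces it induces $k\gamma h'\colon\Lambda_k\to\Lambda_{k-1}$. Let $v$ be the normalised valuation of $K$. The relative indices of the $\Lambda_k$ telescope, so as $r\to\infty$,
\[
\operatorname{length}\frac{\Lambda}{\gamma\partial\Lambda+(\Lambda\cap h^rM)}
\leq\sum_{k=1}^rv\bigl(\det(k\gamma h'\mid M/hM)\bigr)+O(1)\leq cr+O(1).
\]
Here $c$ depends only on $K$, $b$, $\gamma$ and $h$, because $v(r!)\leq rv(p)/(p-1)$.

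By (F), $Q=H^1_\dR(V,\E)$ is finite-dimensional and Hausdorff. As $M$ is dense in $\E(V)$, the map $\theta\colon M\to Q$ is surjective. It is continuous for the supremum norm on $S_1$. So $\theta(\Lambda)$ is a lattice, and $\theta(\Lambda\cap h^rM)\subseteq\pi^{r-O(1)}\theta(\Lambda)$. Since $\theta\partial=0$, the length above is at least $(r-O(1))\,v(\pi)\dim Q$. Hence $\dim Q\leq c/v(\pi)$.
\end{proof}

Write $H^i(V_m,A_m)$ for the relative de Rham cohomology of $\E$. Restriction from $V_m$ to $A_m$ is injective on $H^0_\dR$. It is surjective on $H^1_\dR$ by (F), since $\E(V_m)$ is dense in $\E(A_m)$. So the relative cohomology is concentrated in degree one, and by Lemma~\ref{lem:bound} its dimension is bounded. Put
\[
h_m=\dim H^1(V_m,A_m)^{\pi^mN}.
\]
For $l<m$, Kiehl's Theorem B gives the Mayer--Vietoris sequence
\begin{equation}\label{eq:MV}
0\to\E(T_{l,m+1})\to\E(T_{l,m})\oplus\E(T_{m-1,m+1})\to\E(T_{m-1,m})\to0.
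\end{equation}
So the relative cohomology of $(T_{l,m+1},T_{l,m})$ is a sum of $q_F^m$ copies of $H^1(V_m,A_m)$. By induction there is a constant $c_1$ with
\begin{equation}\label{eq:total}
\dim H^1_\dR(T_{1,m},\E)\leq c_1q_F^m\qquad(m\geq2).
\end{equation}

\subsection{Twisting by characters}

Let $R$ be a commutative Banach $K$-algebra. We say that a character $\chi\colon N\to R^\times$ has \emph{level at most $m$} if there is a $\xi\in R$ such that $\pi^{m-1}\xi$ has spectral radius less than $\omega$ and $\chi(a)=\exp(a\xi)$ for $a\in\pi^mN$. For such a $\chi$, and any of the spaces $T=T_{l,m'}$, consider the complex
\begin{equation}\label{eq:complex}
R\hot_K\E(T)\xrightarrow{\ \partial-\xi\ }R\hot_K\E(T)
\end{equation}
in degrees $0$ and $1$, on which $a\in N$ acts as $\chi(a)^{-1}\otimes a$.

The space $T$ is exhausted by affinoids $\{r\leq\delta\leq r'\}\subset U_{m'}$. With respect to a basis of $\E(U_{m'})$, Cauchy's inequality bounds the norm of $\partial$ on all of them at once. Hence $\cA_n$ acts on $\E(T)$ for large $n$. A small $a\in N$ therefore acts on \eqref{eq:complex} as
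\[
\exp(a(\partial-\xi))=1+(\partial-\xi)\sum_{k\geq1}\frac{a^k(\partial-\xi)^{k-1}}{k!},
\]
which is homotopic to the identity, compatibly with restriction. So $N$ acts on the cohomology, and on relative cohomology, through a finite quotient.

Let $H^i(T,\chi)$ be the $N$-invariants in the cohomology of \eqref{eq:complex}. They agree with the coinvariants. Thus, if $a_1,\dots,a_e$ is a $\ZZ_p$-basis of $N$ and $M=R\hot\E(T)$, then
\begin{equation}\label{eq:coker}
H^1(T,\chi)=\operatorname{coker}\bigl(d_T\colon M^{e+1}\to M\bigr),
\end{equation}
where $d_T=(\partial-\xi,\,a_1-\chi(a_1),\dots,a_e-\chi(a_e))$.

\begin{lem}\label{lem:step}
If $\chi$ has level at most $m$, where $m\geq1$ and $l<m$, there is an exact sequence
\[
H^0(T_{l,m},\chi)\to R^{h_m}\to H^1(T_{l,m+1},\chi)\to H^1(T_{l,m},\chi)\to0.
\]
\end{lem}

\begin{proof}
By \eqref{eq:MV}, the twisted relative cohomology of $(T_{l,m+1},T_{l,m})$ is induced from $\pi^mN$ to $N$ from that of $(V_m,A_m)$. The function $\exp(\xi z)$ converges on $V_m$. Multiplication by it identifies the untwisted complex of $(V_m,A_m)$, tensored with $R$, with the twisted one, and does so $\pi^mN$-equivariantly. The untwisted complex has finite-dimensional cohomology, so $R\hot-$ commutes with taking its cohomology. The $N$-invariant relative cohomology is therefore $R^{h_m}$, placed in degree one.
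\end{proof}

\subsection{Counting on the character variety}

\begin{prop}\label{prop:vanishing}
We have $h_m=0$ for all large $m$.
\end{prop}

\begin{proof}
Let $\bC$ be a completed algebraic closure of $K$. By \cite[\S3]{ST01}, the variety of locally $F$-analytic characters of $N$ is isomorphic over $\bC$ to the Lubin--Tate open unit disc, compatibly with the $\O_F$-module structures. Choose its coordinate $Z$ so that $\chi\mapsto\chi(\pi\,\cdot\,)$ is given by $[\pi](Z)=\pi Z+Z^{q_F}$. Put
\[
e_k=(q_F-1)q_F^{k-1},\qquad r_k=|\pi|^{1/e_k}.
\]
The circle $|Z|=r_k$ contains $e_k$ characters of finite order. The universal character on the affinoid $|Z|\leq r_1$ has level at most some $\nu\geq1$. Since $[\pi^{k-1}]$ maps $|Z|\leq r_k$ into this affinoid, the universal character on $|Z|\leq r_k$ has level at most $k+\nu$.

Choose $n$ such that $\cA_n$ acts on $\E(T_{1,2})$. By quasi-compactness, the characters of $N$ given by $\bC$-points of $\cA_n$ lie in a disc $|Z|<r_{k_0}$. For $k\geq k_0$, let $R_k$ be the ring of functions on the annulus $r_{k_0}\leq|Z|\leq r_k$. It is a principal ideal domain. Let $\chi_k$ be its universal character, and put $m=k+\nu$ and $m_0=k_0+\nu$.

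\emph{Step 1: vanishing near the outer boundary.} Let $(R,\chi)$ be either $(R_k,\chi_k)$ or a $\bC$-point of it. The $\bC$-affinoid algebra $R\hot_K\cA_n$ acts on $H^i(T_{1,2},\chi)$, and the elements $\chi(a)\otimes1-1\otimes a$ act as zero. They have no common zero, by the choice of $k_0$, so they generate the unit ideal. Hence $H^i(T_{1,2},\chi)=0$ for $i=0,1$. Every component of $T_{1,i}$ meets $T_{1,2}$, so also $H^0(T_{1,i},\chi)=0$ for all $i\geq2$.

\emph{Step 2: the $R_k$-module $Q=H^1(T_{1,m},\chi_k)$ is finitely generated.} Both maps
\[
H^1(T_{0,m+1},\chi_k)\to H^1(T_{1,m+1},\chi_k)\to H^1(T_{1,m},\chi_k)
\]
are surjective. For the first, use Step 1 and Mayer--Vietoris for $T_{0,m+1}=T_{0,2}\cup T_{1,m+1}$. For the second, use Lemma~\ref{lem:step}. The restriction $\operatorname{res}\colon\E(T_{0,m+1})\to\E(T_{1,m})$ factors through the restriction from the affinoid $\{|\pi|^{m+1/2}\leq\delta\leq|\pi|^{1/2}\}$ to the relatively compact affinoid $\{|\pi|^m\leq\delta\leq|\pi|\}$. So it is nuclear, and stays nuclear after applying $R_k\hot-$. By \eqref{eq:coker}, the map $s=(\operatorname{res},d_{T_{1,m}})$ is surjective. Now apply Lemma~\ref{lem:schwartz} with $u=(\operatorname{res},0)$.

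\emph{Step 3: the count.} By \eqref{eq:coker}, the fibre of $Q$ at a point $\chi$ is $H^1(T_{1,m},\chi)$. If $\chi$ lies on the circle $|Z|=r_{k_0}$, it has level at most $m_0$. Then Step 1 and Lemma~\ref{lem:step} give
\[
\dim_\bC H^1(T_{1,m},\chi)\geq h_{m_0}+\dots+h_{m-1}.
\]
There are infinitely many such $\chi$. So the rank of $Q$ satisfies the same inequality, and hence so does the dimension of \emph{every} fibre. At a character of finite order we have $\xi=0$, and the fibre is the corresponding eigenspace of $\bC\otimes_KH^1_\dR(T_{1,m},\E)$. Summing over the $e_k$ such characters on $|Z|=r_k$ and using \eqref{eq:total}, we obtain
\[
(q_F-1)q_F^{k-1}\,(h_{m_0}+\dots+h_{k+\nu-1})\leq c_1q_F^{k+\nu}.
\]
As $k$ is arbitrary, $\sum_mh_m$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
Let $\chi\colon N\to\cA_n^\times$ be the tautological character. Choose $m\geq1$ such that $\chi$ has level at most $m$ and $h_i=0$ for all $i\geq m$. Let $\phi\colon\E(U)\to W$ be a map as in the theorem. By continuity and density it extends to $\E(T')$, where $T'=T_{-1,m'}$ for some $m'\geq m$. Put $T=T_{-1,m}$, $M'=\cA_n\hot\E(T')$ and $M=\cA_n\hot\E(T)$.

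The $\cA_n$-linear extension $\phi'\colon M'\to W$ of $\phi$ factors through $H^1(T',\chi)$, by \eqref{eq:coker}. By Lemma~\ref{lem:step}, $H^1(T',\chi)\to H^1(T,\chi)$ is bijective. So $\phi'$ induces a linear map $M\to W$. Its composite with the surjection $(\operatorname{res},d_T)\colon M'\oplus M^{e+1}\to M$ is $(\phi',0)$, so it is continuous by the open mapping theorem. Since $T\subset U_m$, the composite $\E(U_m)\to\E(T)\to M\to W$ is the required extension.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:radius}]
Exhaust the open polydisc by closed ones. After a finite extension of $K$ and a rescaling, we may assume that $\bL$ is defined on the closed unit polydisc, of dimension $d$ say. Vector bundles on it are free. Let $\Phi=\sum_k\Phi_k$ be the formal solution matrix at the origin, with $\Phi_0=1$ and $\Phi_k$ homogeneous of degree $k$.

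Let $K_1$ be the completion of $K(a_1^{1/p^\infty},\dots,a_d^{1/p^\infty})$ for the Gauss norm in variables $a_i$. It is discretely valued with perfect residue field. The pullback of $\bL$ to the closed unit disc over $K_1$ along $z\mapsto(a_1z,\dots,a_dz)$ is de Rham, and its connection is the pullback of $D_\dR(\bL)$. By Theorem~\ref{thm:generic} and the transfer principle, $\sum_k\Phi_k(a)z^k$ converges for $|z|<\rho(b)$. But $|\Phi_k(a)|$ is the Gauss norm of $\Phi_k$. So $\Phi$ converges on the open polydisc of radius $\rho(b)$, and so does its inverse, by the same argument for the dual.

Optimality is clear if $b<p-1$. Suppose that $p^{n-1}(p-1)\leq b<p^n(p-1)$ with $n\geq1$. Push $\ZZ_p$ forward along the covering $y^{p^n}=1+z_1$, and divide by its pushforward along $y^{p^{n-1}}=1+z_1$. This gives a de Rham local system of rank $p^{n-1}(p-1)$, which we complete to rank $b$ by trivial summands. Its connection has the solution $(1+z_1)^{-1/p^n}y$. The coefficient of $z_1^k$ in this binomial series has absolute value $|p|^{-nk}/|k!|$, so its radius of convergence is exactly $\omega|p|^n$.
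\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monodromy}]
Enlarge $K$ and choose $a\in K$ with $r<|a|<\rho(b)$. The torus $\{|z_i-a|=|a|\text{ for all }i\}$ contains the closed polydisc of radius $r$. By Theorem~\ref{thm:radius}, $D_\dR(\bL)$ has a basis of horizontal sections on it. Shimizu's theorem \cite[\S\S7--9]{Shimizu} states that a de Rham local system on such a torus with this property becomes horizontal semistable after a finite extension of $K$, and is then semistable at every classical point.
\end{proof}

We turn to Theorem~\ref{thm:AW}. For any quasi-Stein open $V\subseteq\Omega$, the Katz--Oda spectral sequence has two columns. It gives exact sequences
\begin{equation}\label{eq:leray}
0\to H^1_\dR(V,\E^{q-1})\to H^q_\dR(f^{-1}V)\to H^0_\dR(V,\E^q)\to0.
\end{equation}

\begin{lem}\label{lem:strong}
The connection $\E^q$ is strongly equivariant.
\end{lem}

\begin{proof}
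Let $Y\subset\Sigma$ be a quasi-compact open. We first show that each class in $H^*_\dR(Y)$ is fixed by an open subgroup of $G$. Let $T$ run through the quasi-compact open neighbourhoods of the diagonal in $Y\times Y$. Restriction to the diagonal gives an isomorphism
\[
\varinjlim_TH^*_\dR(T)\cong H^*_\dR(Y).
\]
Indeed, Mayer--Vietoris reduces this to the case of an affinoid with \'etale coordinates. There the products of $Y$ with small polydiscs are cofinal \cite[Satz 1.18]{KiehlDR}, and the Poincar\'e lemma holds in the limit. So the two pullbacks of a given class agree on some $T$. By continuity of the action, the graph of $g$ lies in $T$ for all $g$ near $1$, and such $g$ fix the class.

Now let $V\subset\Omega$ be a connected affinoid. Choose a nonempty affinoid $V'\subset V$ on which $\E^q$ has a horizontal basis. By \eqref{eq:leray} and the above, applied to $Y=f^{-1}V'$, this basis is fixed by all $g$ near $1$. It is also fixed by $\exp(\nabla_{u_g})$. Both operators are semilinear over the action of $g$ on functions. So they agree on $\E^q(V')$, and hence on its subspace $\E^q(V)$.
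\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AW}]
Choose $k\geq1$ such that $G$ contains the principal congruence subgroup $H$ of level $\pi^k$ in $\GL_2(\O_F)$, respectively $\SL_2(\O_F)$. Then $\bP$ is covered by an affinoid contained in $\Omega$ and by the finitely many $\GL_2(\O_F)$-translates of the disc $|z|\leq|\pi|^k$. On the affinoid in $\Omega$, Lemma~\ref{lem:criterion} applies to the constant inverse system, and Lemma~\ref{lem:sheaf} gives the result.

Let $X$ be one of the discs; the group $H$ is $X$-small. After a change of coordinate in $\GL_2(F)$, $X$ is the closed unit disc and $H$ contains the translation group $N=\O_F$. By Lemma~\ref{lem:strong} we are in the setting of Section~\ref{sec:equivariant}. Assumption (M) holds with $\rho=\rho(b)$, where $b$ is the rank of $\E^q$, by Theorem~\ref{thm:generic}.

To verify (F), note that $\Omega$ and $\Sigma$ are partially proper. So they carry canonical dagger structures, and the de Rham cohomology of a partially proper open is the same in the rigid and in the dagger sense \cite[\S\S2--3]{GK1}. Each of $V_m$ and $A_m$ is the complement of a quasi-compact open in an affinoid of $\Omega$. Hence its preimage in $\Sigma$, which is partially proper, is the complement of a quasi-compact open in a smooth quasi-compact dagger space. Such a space has finite-dimensional de Rham cohomology by Grosse-Kl\"onne's theorem \cite[Theorem 3.6]{GK2}. Now (F) follows from \eqref{eq:leray}.

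We apply Lemma~\ref{lem:criterion} with $A=\O(X)$, $B=\Dcap(X,H)$ and $M^m=\E^q(U_m)$. For (a), take the products of a basis of $M^{m+1}$ with the monomials in the functions $\pi^{m+1}/(z-a)$, where $a$ runs through representatives of $\O_F/\pi^{m+2}\O_F$. These functions generate the affinoid algebra $\O(U_{m+1})$ over $A$, and they have norm at most $|\pi|$ on $U_m$. For (b), observe that for each $n$ the elements $\partial$ and $a\in N$ of $B_n$ define a continuous map $\cA_{n'}\to B_n$ once $n'$ is large. So (b) follows from Theorem~\ref{thm:extension}.

Thus $\E^q(X\cap\Omega)$ is a coadmissible $\Dcap(X,H)$-module, and Lemma~\ref{lem:sheaf} identifies its localisation with $(j_*\E^q)|_X$.
\end{proof}

\begin{remark}\label{rem:examples}
Let $H$ be a principal congruence subgroup, let $\ell$ be prime to $p$, and suppose that $K$ contains the unramified quadratic extension of $F$. Recall that $\O(\Omega)^\times/K^\times$ is the group of $\ZZ$-valued measures of mass zero on $\bP^1(F)$. Since $H$ is pro-$p$, any assignment of masses in $\ZZ/\ell$ with sum zero to its orbits comes from an $H$-invariant measure modulo $\ell$. If $u$ is a unit lifting this measure, the action of $H$ lifts continuously to the covering $y^\ell=u$. Theorem~\ref{thm:AW} applies to all these coverings, although their classes are not $G^0$-invariant unless the masses are equal.
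\end{remark}

\end{document}
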